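# Additive energy on lattice spheres by reduction modulo many primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a set of integer points on the sphere $|x|^2=m$ in $\mathbb R^4$. We prove that the additive energy of $A$ is $O_\epsilon(m^\epsilon|A|^{11/5})$, improving Mudgal's exponent $7/3-1/2766$. For every $s\ge3$ we prove that the $s$-fold energy is $O_\epsilon(m^\epsilon|A|^{2s-2+1/9})$. The same method shows that Laplace eigenfunctions on $\mathbb T^3$ satisfy $\|f\|_5\ll_\epsilon m^\epsilon\|f\|_2$, extending the known range of Bourgain's conjecture from $L^4$ to $L^5$.

## 1. Introduction

For an integer $m\ge1$ let $S_{d,m}=\{a\in\mathbb Z^d:|a|^2=m\}$. For a finite subset $A$ of an abelian group let
$$E_s(A)=\#\{(a_1,\dots,a_{2s})\in A^{2s}:a_1+\dots+a_s=a_{s+1}+\dots+a_{2s}\}.$$
We write $X\lessapprox Y$ if $X\le C_\epsilon m^\epsilon Y$ for every $\epsilon>0$. We put $e(t)=e^{2\pi it}$ and give $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ its Haar probability measure.

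Bourgain [B] conjectured that $\|f\|_{2d/(d-2)}\lessapprox\|f\|_2$ whenever $d\ge3$ and $\hat f$ is supported on $S_{d,m}$. For $d=4$ this is equivalent to the bound $E_2(A)\lessapprox|A|^2$ for all $A\subset S_{4,m}$. It would give $E_s(A)\lessapprox|A|^{2s-2}$ for all $s\ge2$.

### Previous results

For $A\subset S_{4,m}$, Bourgain and Demeter [BD1] proved $E_2(A)\lessapprox|A|^{7/3}$. This exponent is sharp if the sphere is replaced by the paraboloid. The main theorem of Mudgal [M, Theorem 1.2] goes below it:
$$E_s(A)\ll_{s,\epsilon}m^\epsilon|A|^{2s-2+\frac16+(1-\frac1{461})6^{1-s}}\qquad(s\ge2).$$
In particular $E_2(A)\lessapprox|A|^{7/3-1/2766}$. For eigenfunctions on $\mathbb T^4$, interpolating the $L^{10/3}$ and $L^6$ bounds of [BD2] gives $\|f\|_4\lessapprox m^{1/16}\|f\|_2$.

For $d=3$, the bound $\|f\|_t\lessapprox\|f\|_2$ is conjectured for $t\le6$ and known for $t\le4$; see [B, BD2]. Mudgal [M, Theorem 1.3] proved $E_s(A)\ll_{s,\epsilon}m^\epsilon|A|^{2s-5/2+3^{2-s}/2}$ for $A\subset S_{3,m}$.

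To my knowledge these are the best bounds to date. Jing and Wu [JW] recently proved $E_2(X)\ll_\epsilon|X|^{2+\epsilon}$ for finite subsets of a sphere in $\mathbb R^3$. Hu's extension of their method [H] has exponent $7/3$ for a sphere in $\mathbb R^4$. The recent sharp eigenfunction bounds of Xie and Zhang [XZ] and of Pezzi [P] concern $d=2$ and $d\ge5$ respectively.

### New results

**Theorem 1.** For every $A\subset S_{4,m}$,
$$E_2(A)\lessapprox|A|^{2+\frac15},\qquad E_s(A)\lessapprox|A|^{2s-2+\frac19}\quad(s\ge3).$$

This improves Mudgal's theorem for every $s\ge2$. We deduce it from a restriction estimate.

**Theorem 2.** If $\hat f$ is supported on $S_{4,m}$, then $\|f\|_{L^{40/9}(\mathbb T^4)}\lessapprox\|\hat f\|_{\ell^{40/23}}$.

**Corollary 3.** If $\hat f$ is supported on $S_{4,m}$, then $\|f\|_{L^4(\mathbb T^4)}\lessapprox m^{1/22}\|f\|_2$.

In three dimensions the same proof gives the following.

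**Theorem 4.** If $\hat f$ is supported on $S_{3,m}$, then $\|f\|_{L^5(\mathbb T^3)}\lessapprox\|f\|_2$. Consequently $E_s(A)\lessapprox|A|^{2s-5/2}$ for all $A\subset S_{3,m}$ and $s\ge3$.

The conjectures themselves are not settled here. The exponents compare as follows.

| Quantity | Previous | This paper | Conjectured |
|---|---|---|---|
| $E_2$, $d=4$ | $7/3-1/2766$ | $11/5$ | $2$ |
| $E_s$, $s\ge3$, $d=4$ | above $2s-2+1/6$ | $2s-2+1/9$ | $2s-2$ |
| Power of $m$ in the $L^4(\mathbb T^4)$ bound | $1/16$ | $1/22$ | $0$ |
| $E_3$, $d=3$ | $11/3$ | $7/2$ | $3$ |
| Range of the $L^t(\mathbb T^3)$ bound | $t\le4$ | $t\le5$ | $t\le6$ |

### Outline and sources of the method

We split $f=\sum_Cf_C$ according to the residue class of the frequency modulo an integer $q$, and put $g=\sum_C|f_C|^2$. We choose $q$ so that wherever $|f|$ is large, $g$ exceeds twice its mean. On that set $g$ is dominated by its nonzero frequencies. This is the high–low idea of Guth, Maldague and Wang [GMW], used $p$-adically in [GLY].

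The function $g$ is $\frac1q\mathbb Z^d$-periodic. So an $L^4$ estimate modulo $q$, in the spirit of [MT, IK], bounds the integral of $|f|^4$ over that set. What remains is to count repeated differences within cells, a quantity that also appears in [JW].

The modulus $q$ is a product of random primes. As in Gallagher's larger sieve [G], a fixed nonzero integer is rarely divisible by such a prime. This prevents the frequencies from concentrating on the lines that the sphere acquires modulo a prime. In dimension four it also shows that few popular differences are divisible by $q$.

## 2. Tools

From now on $d\in\{3,4\}$ and
$$\gamma=\frac{d-2}{d-1}.$$
We have $|S_{d,m}|\le81m^2$, so $\log(2|A|)\lessapprox1$ for nonempty $A\subset S_{d,m}$. For a prime $p$, the congruence $|x|^2\equiv m$ has at most $2p^{d-1}$ solutions in $\mathbb F_p^d$. We write
$$r_A(u)=\#\{a\in A:a+u\in A\}.$$

We quote three results.

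**(F1)** [M, Lemma 3.4] There is a number $D$ with $1\le D\lessapprox1$ such that any $d-1$ distinct integer translates of $S_{d,m}$ have at most $D$ common points.

This is the divisor bound for lattice points on a circle. The size restriction on the translations in [M] is harmless, because translates that meet differ by a vector of length at most $2\sqrt m$.

**(F2)** [BD2, Theorem 2.2, with periodicity] If $\hat f$ is supported on $S_{4,m}$, then $\|f\|_{10/3}\lessapprox\|f\|_2$.

**(F3)** [BD1, Theorem 5.1] $E_2(S_{4,m})\lessapprox m^2$.

Theorems 2 and 4 use only (F1).

**Lemma 5.** There is a number $\kappa$ with $1\le\kappa\ll\log2m$ and the following property. Let $L\ge2$ be real and let $n$ be an integer with $0<|n|\le8m^2$. Then a uniformly random prime in $(L,2L]$ divides $n$ with probability at most $\kappa/L$.

*Proof.* By Chebyshev's estimates there are $\gg L/\log L$ such primes. At most $\log(8m^2)/\log L$ of them divide $n$. ∎

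## 3. Popular differences in dimension four

The next lemma is a version for differences of the incidence bound in [BD1] and [M, Proposition 6.1]. We give a short proof by reduction modulo a prime.

**Lemma 6.** Let $A\subset S_{4,m}$ have $N\ge1$ elements, and put
$$\omega(u)=\min\{r_A(u),\,r_A(u)^7/N^3\}.$$
Then $\sum_{u\ne0}\omega(u)\lessapprox N$.

*Proof.* For $u\in\mathbb Z^4\setminus\{0\}$ let $H_u=\{a\in A:|a+u|^2=m\}$. Then $r_A(u)\le|H_u|$. By (F1), $|H_u\cap H_{u'}|\le D$ for $u\ne u'$.

Since $\sum_ur_A(u)=N^2$, the vectors $u$ with $|H_u|<16D$ contribute at most $(16D)^6/N$ to the sum.

Now fix $k\ge16D$ and let $T=\{u\ne0:k\le|H_u|<2k\}$. Every $u\in T$ has $|u|\le2\sqrt m$. Put
$$L=\max\{2,\,8\kappa DN/k^2\}.$$
For a prime $p\in(L,2L]$ define
$$W_p(u)=\{a\in A:|a+u|^2\equiv m\pmod p\}.$$
This set contains $H_u$ and depends only on $u\bmod p$. For $u\in T$ and random $p$, Lemma 5 gives
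$$\mathbb E\,|W_p(u)|\le2k+\frac{\kappa N}L\le\frac{k^2}{4D}.$$
By Markov's inequality and averaging, there are a prime $p$ and a set $T'\subset T$ with $|T'|\ge|T|/2$ such that $|W_p(u)|\le k^2/(2D)$ for all $u\in T'$.

For $\xi\in\mathbb F_p^4$ let $T_\xi$ be the set of $u\in T'$ congruent to $\xi$. Put $I_\xi=\sum_{u\in T_\xi}|H_u|$, so that $I_\xi\ge k|T_\xi|$. If $T_\xi\neq\emptyset$, then by Cauchy–Schwarz,
$$I_\xi^2\le|W_p(\xi)|\sum_{u,u'\in T_\xi}|H_u\cap H_{u'}|\le|W_p(\xi)|\big(I_\xi+D|T_\xi|^2\big)\le|W_p(\xi)|\,I_\xi+\tfrac12I_\xi^2.$$
Thus $I_\xi\le2|W_p(\xi)|$. Each $a\in A$ belongs to $W_p(\xi)$ for at most $2p^3$ values of $\xi$. Summing over $\xi$ gives
$$k|T|\le8p^3N\lessapprox N\max\{1,N^3/k^6\}.$$
For $u\in T$ we have $\omega(u)\le2^7k\min\{1,k^6/N^3\}$. Hence $\sum_{u\in T}\omega(u)\lessapprox N$. Summing over $k=2^i\cdot16D\le N$ completes the proof. ∎

## 4. An $L^4$ estimate modulo a prime

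In this section $p$ is an odd prime, and $|x|^2$ means $x\cdot x\in\mathbb F_p$. For a nonempty set $X\subset\{x\in\mathbb F_p^d:|x|^2=m\}$ put
$$\lambda(X)=\max_{x\in X}\#\{y\in X:(x\cdot y)^2=m^2\}.$$
Since $|x\pm y|^2=2(m\pm x\cdot y)$, the condition says that $|x+y|^2=0$ or $|x-y|^2=0$.

**Lemma 7.** With $n=|X|$, we have $E_2(X)\le\big(5n^\gamma+3\lambda(X)\big)n^2$.

*Proof.* Let $X_w=X\cap(w-X)$. Then $\sum_w|X_w|=n^2$, and $E_2(X)$ counts the triples $(w,x,y)$ with $x,y\in X_w$. Write $x'=w-x$ and $y'=w-y$.

Any three of $x,x',y,y'$ determine the triple. So there are at most $3\lambda(X)n^2$ triples for which one of
$$|x+x'|^2,\qquad|x-y|^2,\qquad|x-y'|^2$$
vanishes. There are at most $4n^{2+\gamma}$ triples with $|X_w|\le4n^\gamma$. Let $\mathcal N$ be the set of remaining triples. It suffices to show that $|\mathcal N|\le n^{2+\gamma}$.

Call an affine subspace $V$ *nondegenerate* if the dot product is nondegenerate on its direction space $V-V$. Such a $V$ contains exactly one point orthogonal to $V-V$, which we call its *centre*.

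Fix $(w,x,y)\in\mathcal N$. The set $X_w$ lies in the hyperplane
$$\Pi=\{z:2z\cdot w=|w|^2\}.$$
Since $|w|^2\ne0$, this hyperplane is nondegenerate, with centre $w/2$. Also
$$(x-y)\cdot(x-y')=m-x\cdot w+(y\cdot w-m)=0.$$
So $x-y$ and $x-y'$ are orthogonal vectors of nonzero norm. Hence $x,y,y'$ span a nondegenerate affine plane $\pi_0\subset\Pi$. It contains $(y+y')/2=w/2$, which is therefore its centre. The plane $\pi_0$ is also the affine span of $x,y,w/2$.

We claim that at least $(|X_w|/2)^{d-2}$ tuples in $X^d$ begin with $x,y$ and have affine span $\pi_0$ or $\Pi$.

Since $|x-y|^2\ne0$, the line through $x$ and $y$ contains no other point of $X$. So for each $z\in X_w\setminus\{x,y\}$, the points $x,y,z$ span a plane $\pi\subset\Pi$. There are at least $|X_w|/2$ such $z$, because $|X_w|>4$. If $d=3$, then $\pi=\Pi$ and the claim follows. If $d=4$, we choose a fourth point $z'\in X_w$, and there are two cases.

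- If $w/2\in\pi$, then $\pi=\pi_0$. Every $z'\in X_w$ gives span $\pi_0$ or $\Pi$.
- If $w/2\notin\pi$, then $z'$ and $w-z'$ never both lie in $\pi$. So at least half of the points $z'\in X_w$ give span $\Pi$.

This proves the claim.

Each of these tuples determines $(w,x,y)$, because $w/2$ is the centre of its span. Therefore $|\mathcal N|\,n^{\gamma(d-2)}\le n^d$. Since $d-\gamma(d-2)=2+\gamma$, the proof is complete. ∎

**Lemma 8.** For any complex numbers $(z_\theta)_{\theta\in X}$,
$$p^{-d}\sum_{y\in\mathbb F_p^d}\Big|\sum_{\theta\in X}z_\theta\,e(\theta\cdot y/p)\Big|^4\ll(\log2n)^4\big(n^\gamma+\lambda(X)\big)\Big(\sum_\theta|z_\theta|^2\Big)^2.$$

*Proof.* Number the points of $X$ so that $|z_1|\ge\dots\ge|z_n|$. Let $X^{(i)}$ consist of the points with index in $[2^i,2^{i+1})$. By orthogonality and Lemma 7, the sum over $\theta\in X^{(i)}$ has normalized $L^4$ norm at most
$$|z_{2^i}|\,E_2(X^{(i)})^{1/4}\ll\big(n^\gamma+\lambda(X)\big)^{1/4}2^{i/2}|z_{2^i}|\le\big(n^\gamma+\lambda(X)\big)^{1/4}\|z\|_2.$$
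Apply the triangle inequality to the $O(\log2n)$ blocks. ∎

## 5. A decomposition using random primes

In Sections 5 and 6 we fix $A\subset S_{d,m}$ with $N=|A|\ge1$, and a parameter $0<\eta<1$. Put
$$P=2m^\eta,\qquad\ell=\lceil1/\eta\rceil.$$
The constants implied by $\ll$ and $\lessapprox$ may now depend on $\eta$. In particular, a product of $O(\ell)$ factors that are each $\lessapprox1$ is $\lessapprox1$. Powers of $P$ will always be displayed. When $d=4$, $\omega$ denotes the weight in Lemma 6 for the whole set $A$.

Given $B\subset A$ and distinct odd primes $p_1,\dots,p_\ell$, put $q_0=1$ and $q_i=p_1\cdots p_i$. A *cell of level $i$* is a nonempty intersection of $B$ with a coset of $q_i\mathbb Z^d$.

For a cell $C$ of level $i-1$, let $\overline C$ be its image in $\mathbb F_{p_i}^d$. The *children* of $C$ are the cells of level $i$ contained in $C$. By the Chinese remainder theorem they correspond bijectively to the points of $\overline C$.

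**Lemma 9.** The set $A$ can be partitioned into $\lessapprox1$ sets $B$ with the following property. Each $B$ has its own distinct odd primes $p_1,\dots,p_\ell$ and numbers $N\ge\nu_0\ge\dots\ge\nu_\ell=1$ such that, with $\beta_i=\nu_{i-1}/\nu_i$:

(i) $\beta_i\ll P^{d-1}$ for $1\le i\le\ell$.

(ii) For $0\le i\le\ell$, there are at most $2\nu_0/\nu_i$ cells of level $i$, and each has at most $2\nu_i$ points.

(iii) For $1\le i\le\ell$, every cell $C$ of level $i-1$ satisfies $|\overline C|\le2\beta_i$ and $\lambda(\overline C)\lessapprox\beta_i^\gamma$.

(iv) If $d=4$, then $\sum_{0\ne u\in q_i\mathbb Z^4}\omega(u)\lessapprox N/P^i$ for $0\le i\le\ell$.

*Proof.* Let $A'\subset A$ be nonempty. We find $\lessapprox1$ disjoint sets $B\subset A'$ with these properties that cover at least half of $A'$. Removing them and repeating $O(\log2N)$ times proves the lemma.

*Choosing the primes.* Choose the $p_i$ independently, with $p_i$ uniform among the primes in $(2^{i-1}P,2^iP]$. They are distinct and odd. For $a\in A'$ put
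$$A'_i(a)=A'\cap(a+q_i\mathbb Z^d).$$
Call $a$ *good* if, for every $1\le i\le\ell$,
$$|A'_i(a)|\ge\frac{|A'_{i-1}(a)|}{32\ell\,p_i^{d-1}}\tag{1}$$
and
$$\#\big\{b\in A'_{i-1}(a)\setminus\{a,-a\}:p_i\mid(a\cdot b)^2-m^2\big\}\le\frac{16\ell\kappa}P\,|A'_{i-1}(a)|.\tag{2}$$

Each set $A'_{i-1}(a)$ splits into at most $2p_i^{d-1}$ classes modulo $q_i$. So for each $i$ and any choice of primes, (1) fails for at most a proportion $1/(16\ell)$ of the points of $A'$.

If $b\ne\pm a$, then $0<m^2-(a\cdot b)^2\le m^2$ by the equality case of Cauchy–Schwarz. The set $A'_{i-1}(a)$ depends only on $p_1,\dots,p_{i-1}$. Conditioning on these primes and using Lemma 5 and Markov's inequality, we see that (2) fails for given $a$ and $i$ with probability at most $1/(16\ell)$.

The expected proportion of points that are not good is therefore at most $1/8$. So with probability at least $3/4$, at least half of the points of $A'$ are good.

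Suppose $d=4$. If $u\ne0$ and $\omega(u)>0$, then $u$ has a nonzero coordinate of size at most $2\sqrt m$. By Lemma 5 and independence, $u\in q_i\mathbb Z^4$ with probability at most $(\kappa/P)^i$. Hence, with probability at least $3/4$,
$$\sum_{0\ne u\in q_i\mathbb Z^4}\omega(u)\le4\ell\,(\kappa/P)^i\sum_{u\ne0}\omega(u)\qquad\text{for all }1\le i\le\ell.$$
The same bound is trivial for $i=0$. By Lemma 6 these bounds give (iv).

Fix primes for which at least half of $A'$ is good and, if $d=4$, (iv) holds.

*Sorting the good points.* The *type* of $a$ is the sequence $(\nu_0,\dots,\nu_\ell)$ of powers of $2$ with $\nu_i\le|A'_i(a)|<2\nu_i$. It is nonincreasing and $\nu_0\le N$. Since $q_\ell>P^\ell\ge2\sqrt m$, we have $\nu_\ell=1$. There are at most $(1+\log_2N)^{\ell+1}\lessapprox1$ types.

Let $B$ be the set of good points of one type. Property (i) follows from (1) and $p_i\le2^\ell P$. Distinct cells of level $i$ lie in disjoint sets $A'_i(b)$, each of size between $\nu_i$ and $2\nu_i$. Since $|A'|<2\nu_0$, this gives (ii).

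For (iii), let $C$ be a cell of level $i-1$, and let $x\in\overline C$ be the reduction of $a\in C$. For each $y\in\overline C$ choose $b_y\in C$ reducing to $y$. The sets $A'_i(b_y)$ are disjoint subsets of $A'_{i-1}(a)$, each with at least $\nu_i$ elements. Hence $|\overline C|\le2\beta_i$.

If $(x\cdot y)^2=m^2$ in $\mathbb F_{p_i}$, then every $b\in A'_i(b_y)$ satisfies $p_i\mid(a\cdot b)^2-m^2$. By (2), the number of such $y$ is at most
$$\frac{2+32\ell\kappa\,\nu_{i-1}/P}{\nu_i}\lessapprox1+\frac{\beta_i}P\ll\beta_i^\gamma.$$
The last step uses $\beta_i\ge1$ and $\beta_i^{1-\gamma}=\beta_i^{1/(d-1)}\ll P$. ∎

## 6. Large values

Say that $f$ is *adapted to $A$* if $f(x)=\sum_{a\in A}c_ae(a\cdot x)$ with $|c_a|\le1$. For $B\subset A$ write $f_B(x)=\sum_{a\in B}c_ae(a\cdot x)$. Put
$$\Phi(J)=\begin{cases}N^2J^{-1/2}&\text{if }d=3,\\ N^{7/3}J^{-2/9}&\text{if }d=4.\end{cases}$$

**Proposition 10.** If $f$ is adapted to $A$ and $J\ge1$, then
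$$\int_{\{|f|^2>JN\}}|f|^4\lessapprox\Phi(J).$$

*Proof.* Let $B$ be one of the sets in Lemma 9. We first show that there is a constant $K=K(\eta)\ge1$ such that
$$\int_{\{|f_B|^2>KP^3JN\}}|f_B|^4\lessapprox P^2\,\Phi(J)\qquad(1\le J\le N).\tag{3}$$

**Step 1: the modulus.** Let $j\ge0$ be the least index with $\nu_j\le N/J$. It exists because $\nu_\ell=1$. Put
$$q=q_j,\qquad Q=P^j,\qquad M=\nu_0/\nu_j=\beta_1\cdots\beta_j.$$
If $j=0$, then $M=1$. If $j\ge1$, then $\nu_{j-1}>N/J$, and so $M\le\beta_jJ$. In either case Lemma 9(i) gives
$$4M\le KP^3J,\qquad M\ll Q^{d-1},\tag{4}$$
for a suitable $K=K(\eta)$.

Define
$$g=\sum_{C\text{ of level }j}|f_C|^2,\qquad\Omega=\{x:g(x)>2N\}.$$
There are at most $2M$ cells of level $j$, so $|f_B|^2\le2Mg$ by Cauchy–Schwarz. By (4), the domain of integration in (3) is contained in $\Omega$.

The function $\hat g$ is supported on $q\mathbb Z^d$ and satisfies $|\hat g(u)|\le r_B(u)$. In particular $0\le\hat g(0)\le N$. By Lemma 9(ii),
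$$\sum_{u\in q\mathbb Z^d}r_B(u)=\sum_{C\text{ of level }j}|C|^2\le\frac{2N^2}J.\tag{5}$$

**Step 2: averaging over the periods of $g$.** Define commuting averaging operators
$$\mathcal A_iF(x)=p_i^{-d}\sum_{y\in\{0,\dots,p_i-1\}^d}F(x+y/p_i).$$
We claim that, pointwise on $\mathbb T^d$,
$$\mathcal A_1\cdots\mathcal A_j|f_B|^4\lessapprox M^\gamma g^2.\tag{6}$$

Let $1\le i\le j$ and let $C$ be a cell of level $i-1$. If its child $C'$ corresponds to $\theta\in\overline C$, then
$$f_{C'}(x+y/p_i)=f_{C'}(x)\,e(\theta\cdot y/p_i).$$
Apply Lemma 8 with $X=\overline C$ and $z_\theta=f_{C'}(x)$. By Lemma 9(iii),
$$\mathcal A_i|f_C|^4\lessapprox\beta_i^\gamma\Big(\sum_{C'\text{ child of }C}|f_{C'}|^2\Big)^2.$$
Now apply $\mathcal A_{i+1}\cdots\mathcal A_j$, take square roots, and use the triangle inequality in $L^2$ of this average. This gives
$$\big(\mathcal A_i\cdots\mathcal A_j|f_C|^4\big)^{1/2}\lessapprox\beta_i^{\gamma/2}\sum_{C'\text{ child of }C}\big(\mathcal A_{i+1}\cdots\mathcal A_j|f_{C'}|^4\big)^{1/2},$$
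where an empty product of operators is the identity. Iterating from $i=1$ to $i=j$ proves (6).

**Step 3: removing the zero frequency.** Since $\hat g$ is supported on $q\mathbb Z^d$, the set $\Omega$ is invariant under all the translations in $\mathcal A_1,\dots,\mathcal A_j$. On $\Omega$ we have $g\le2(g-\hat g(0))$. By (6) and Parseval's identity,
$$\int_\Omega|f_B|^4=\int_\Omega\mathcal A_1\cdots\mathcal A_j|f_B|^4\lessapprox M^\gamma\int_{\mathbb T^d}|g-\hat g(0)|^2\le M^\gamma\,\Sigma,\tag{7}$$
where
$$\Sigma=\sum_{0\ne u\in q\mathbb Z^d}r_B(u)^2.$$

**Step 4: bounding $\Sigma$.** Suppose $d=3$. By (F1), $r_B(u)\le D$ for $u\ne0$. Then (4) and (5) give
$$M^{1/2}\Sigma\lessapprox(P^3J)^{1/2}\,\frac{N^2}J\le P^2\,\Phi(J).$$

Suppose $d=4$. If $r_A(u)>N^{1/2}$, then $r_B(u)\le r_A(u)=\omega(u)$. By Lemma 9(iv), these $u$ contribute to $\Sigma$ at most
$$\Big(\sum_{0\ne u\in q\mathbb Z^4}\omega(u)\Big)^2\lessapprox\frac{N^2}{Q^2}.$$
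For the other $u$ we have $r_B(u)^7\le N^3\omega(u)$. By Hölder's inequality, (5) and Lemma 9(iv), they contribute at most
$$\Big(\sum_{u\in q\mathbb Z^4}r_B(u)\Big)^{5/6}\Big(N^3\sum_{0\ne u\in q\mathbb Z^4}\omega(u)\Big)^{1/6}\lessapprox\Big(\frac{N^2}J\Big)^{5/6}\Big(\frac{N^4}Q\Big)^{1/6}.$$
By (4) we have $Q\gg M^{1/3}$ and $M\ll P^3J$. Therefore
$$M^{2/3}\Sigma\lessapprox N^2+N^{7/3}J^{-5/6}M^{11/18}\ll N^2+P^2N^{7/3}J^{-2/9}\ll P^2\,\Phi(J),$$
where the last step uses $J\le N$. Together with (7), this proves (3) in both dimensions.

**Step 5: summing the pieces.** Let $B_1,\dots,B_h$ be the partition in Lemma 9, so that $h\lessapprox1$. Put $G=h^2KP^3$, so that $1\le G\lessapprox P^3$. At every point some $i$ satisfies $|f_{B_i}|\ge|f|/h$. Hence, for $1\le J\le N$, (3) gives
$$\int_{\{|f|^2>GJN\}}|f|^4\le h^4\sum_{i=1}^h\int_{\{|f_{B_i}|^2>KP^3JN\}}|f_{B_i}|^4\lessapprox P^2\,\Phi(J).\tag{8}$$

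Now let $J\ge1$ be arbitrary, and let $I(J)$ be the integral in the proposition.

- If $J>N$, then $I(J)=0$, because $|f|\le N$.
- If $G\le J\le N$, apply (8) with $J/G$ in place of $J$. This gives $I(J)\lessapprox P^2G^{1/2}\Phi(J)$.
- If $J<G$, use $\int|f|^2\le N$ and the case $J=1$ of (8). This gives
$$I(J)\le GN^2+\int_{\{|f|^2>GN\}}|f|^4\lessapprox P^3\Phi(1)\le P^3G^{1/2}\Phi(J).$$

In every case $I(J)\lessapprox P^5\Phi(J)$, so $I(J)\le C_\eta m^{6\eta}\Phi(J)$. Since $\eta$ is arbitrary, the proposition follows. ∎

## 7. Proofs of the main results

Let $f$ be adapted to a set $A\subset S_{d,m}$ of size $N\ge1$. Put $\delta=1/2$ if $d=3$ and $\delta=2/9$ if $d=4$. The set $\{|f|^2\le N\}$ contributes at most $N^{2+\delta}$ to $\int|f|^{4+2\delta}$. Splitting the rest dyadically gives
$$\int|f|^{4+2\delta}\le N^{2+\delta}+\sum_{\substack{J=1,2,4,\dots\\ J\le N}}(2JN)^\delta\int_{\{|f|^2>JN\}}|f|^4.$$
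By Proposition 10,
$$\int_{\mathbb T^3}|f|^5\lessapprox N^{5/2}\quad(d=3),\qquad\int_{\mathbb T^4}|f|^{40/9}\lessapprox N^{23/9}\quad(d=4).\tag{9}$$

We pass to general coefficients by a standard argument.

**Lemma 11.** Let $t,\sigma,Z\ge1$. Suppose $\|f\|_t\lessapprox Z|A|^{1/\sigma}$ for all $A\subset S_{d,m}$ and all $f$ adapted to $A$. Then $\|f\|_t\lessapprox Z\|\hat f\|_{\ell^\sigma}$ whenever $\hat f$ is supported on $S_{d,m}$.

*Proof.* Normalize so that $\|\hat f\|_{\ell^\sigma}=1$. For $1\le2^i\le81m^2$ let
$$A_i=\{a:2^{-i-1}<|\hat f(a)|\le2^{-i}\}.$$
Then $|A_i|^{1/\sigma}\le2^{i+1}$, and $2^if_{A_i}$ is adapted to $A_i$. So $\|f_{A_i}\|_t\lessapprox Z$. The remaining coefficients have size at most $1/(81m^2)$, so they contribute a function bounded by $1$. Sum over the $O(\log2m)$ values of $i$. ∎

**Proof of Theorem 2.** Apply (9) and Lemma 11 with $t=40/9$, $\sigma=40/23$ and $Z=1$. ∎

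**Proof of Theorem 1.** Take $f=\sum_{a\in A}e(a\cdot x)$, so that $E_s(A)=\int|f|^{2s}$. Note that $4=\frac25\cdot\frac{10}3+\frac35\cdot\frac{40}9$. By Hölder's inequality, (F2) and (9),
$$E_2(A)\le\Big(\int|f|^{10/3}\Big)^{2/5}\Big(\int|f|^{40/9}\Big)^{3/5}\lessapprox N^{\frac53\cdot\frac25+\frac{23}9\cdot\frac35}=N^{11/5}.$$
For $s\ge3$ we have $2s>40/9$. Since $|f|\le N$,
$$E_s(A)\le N^{2s-40/9}\int|f|^{40/9}\lessapprox N^{2s-2+1/9}.\qquad∎$$

**Proof of Corollary 3.** Let $f$ be adapted to $A\subset S_{4,m}$. By orthogonality, Theorem 1 and (F3),
$$\int|f|^4\le E_2(A)\le E_2(A)^{10/11}E_2(S_{4,m})^{1/11}\lessapprox m^{2/11}|A|^2.$$
Apply Lemma 11 with $t=4$, $\sigma=2$ and $Z=m^{1/22}$. ∎

**Proof of Theorem 4.** The $L^5$ bound follows from (9) and Lemma 11 with $t=5$, $\sigma=2$ and $Z=1$. For $f=\sum_{a\in A}e(a\cdot x)$ and $s\ge3$,
$$E_s(A)\le N^{2s-5}\int|f|^5\lessapprox N^{2s-5/2}.\qquad∎$$

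## References

[B] J. Bourgain, *Eigenfunction bounds for the Laplacian on the $n$-torus*, Internat. Math. Res. Notices 1993, no. 3, 61–66.

[BD1] J. Bourgain and C. Demeter, *New bounds for the discrete Fourier restriction to the sphere in 4D and 5D*, Int. Math. Res. Not. 2015, no. 11, 3150–3184.

[BD2] J. Bourgain and C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015), 351–389.

[G] P. X. Gallagher, *A larger sieve*, Acta Arith. 18 (1971), 77–81.

[GLY] S. Guo, Z. K. Li and P.-L. Yung, *Improved discrete restriction for the parabola*, Math. Res. Lett. 30 (2023).

[GMW] L. Guth, D. Maldague and H. Wang, *Improved decoupling for the parabola*, J. Eur. Math. Soc. 26 (2024).

[H] X. Hu, *Complexity-sensitive additive energy and off-diagonal Young inequalities on bounded-degree algebraic varieties*, arXiv:2608.18956.

[IK] A. Iosevich and D. Koh, *Extension theorems for spheres in the finite field setting*, arXiv:0712.1627.

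[JW] Y. Jing and S. Wu, *Near diagonal additive energy bound for points on algebraic surfaces*, arXiv:2608.14467.

[M] A. Mudgal, *Additive energies on spheres*, arXiv:2105.06925.

[MT] G. Mockenhaupt and T. Tao, *Restriction and Kakeya phenomena for finite fields*, Duke Math. J. 121 (2004), 35–74.

[P] D. Pezzi, *Sharp eigenfunction bounds on the torus for large $p$*, arXiv:2603.10927.

[XZ] G. Xie and C. Zhang, *Sharp bounds for toral eigenfunctions and threefold additive energy on circles*, arXiv:2610.37423.
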